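\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lD}{\mathsf{D}}
\newcommand{\hD}{\widehat{\mathsf{D}}}
\newcommand{\flD}{\mathsf{fD}}
\newcommand{\Ass}{\mathsf{Ass}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\QOp}{\mathsf{Q}}
\newcommand{\Op}{\mathcal{O}\mathrm{p}}
\newcommand{\Mon}{\mathcal{M}\mathrm{on}}
\newcommand{\Pair}{\mathcal{P}\mathit{air}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\RMod}{\mathrm{RMod}}
\newcommand{\BMod}{\mathrm{BMod}}
\newcommand{\SO}{\mathrm{SO}}
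\renewcommand{\O}{\mathrm{O}}
\newcommand{\Ta}{\widehat{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Reflections and the rigidity of the little disks operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $2$-completed little $n$-disks operad, taken with its coordinate reflections, is determined by its mod $2$ cohomology, and that its only homotopy automorphisms are the sign changes. We compute the automorphism spaces of several $2$-completed framed little disks operads, in every dimension. We also show that for $n\geq 4$ no Adams operation of infinite order on $\SO(n)$ extends to the $2$-completed framed little $n$-disks operad.
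\end{abstract}

\maketitle

\section{Introduction}

Let $\lD_n$ be the little $n$-disks operad, with $\lD_n(0)=*$, and let $G\subset \O(n)$ be a closed subgroup. The framed operad $\lD_n\rtimes G$ has the space $\lD_n(r)\times G^{r}$ in arity $r$. For $G=\SO(n)$ it is the framed little disks operad $\flD_n$.

Two basic questions about these operads are how to recognize them and what their homotopy automorphisms are. For $n=2$ all spaces involved are aspherical, and both questions reduce to group theory. This leads to Fiedorowicz's recognition principle \cite{Fie}, and to the Grothendieck--Teichm\"uller groups as automorphism groups of completions of $\lD_2$ and $\flD_2$ \cite{Fr,Ho,BHR,HW}; see \cite{BR,Si} for recent extensions. For $n\geq3$ there are answers over $\Q$, in terms of graph complexes \cite{FW,FTW}. In this paper we answer both questions at the prime $2$ and in every dimension, for the operad $\lD_n$ together with its reflections.

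We write $\widehat{X}$ for the $2$-profinite completion, and $H^*$ for cohomology with coefficients in $\F_2$. Let $R_n=\O(1)^n$ be the group of sign changes and $W_n=R_n\rtimes\Sigma_n$ the symmetry group of the cube. For $s\leq n$ the group $W_s$ acts on the last $s$ coordinates of $\R^n$. All actions and equivariant maps are meant in the homotopy coherent (Borel) sense. An operad $\QOp$ is \emph{reduced} if $\QOp(0)\simeq\QOp(1)\simeq *$. We call a reduced operad $\QOp$ with an action of $R_n$ a \emph{cohomology $n$-disks operad} if the following two conditions hold.
\begin{enumerate}[label=(\alph*)]
\item There is an $R_n\times\Sigma_2$-equivariant equivalence $\widehat\QOp(2)\simeq\widehat S^{n-1}$, with $\Sigma_2$ acting antipodally.
\item For each $r$ the algebra $H^*(\QOp(r))$ has dimension $r!$, and it is generated by the classes pulled back along the $\binom r2$ maps $\QOp(r)\to\QOp(2)$ that forget all but two inputs.
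\end{enumerate}
The operad $\lD_n$ is an example \cite{Co}. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $n\geq1$.
\begin{enumerate}
\item For every cohomology $n$-disks operad $\QOp$ there is an $R_n$-equivariant equivalence $\hD_n\simeq\widehat\QOp$. More precisely, the space $\Map^h_{R_n\Op}(\hD_n,\widehat\QOp)$ is equivalent to a set with $2^n$ elements, and all of them are equivalences.
\item For $0\leq s\leq n$, taking homotopy fixed points gives an equivalence of monoids
\[
\Aut^h_{R_s\Op}(\hD_n)\simeq R_s\times\Aut^h_{\Op}(\hD_{n-s}).
\]
In particular $\Aut^h_{R_n\Op}(\hD_n)\simeq R_n$.
\end{enumerate}
\end{thm}

The closest relative of the first part is the intrinsic formality theorem of Fresse and Willwacher \cite{FW}. It characterizes the rationalization of $\lD_n$, $n\geq3$, by its homology, together with one involution when $4$ divides $n$. Theorem \ref{thm:main} involves no formality, and it also makes the equivalence unique up to signs. Unlike Berger's criterion \cite{Be}, it requires no cell decomposition of the operad.

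To pass to framed operads we use the following result.

\begin{thm}[{Horel--Willwacher \cite[Theorem 1.1]{HW}}]\label{thm:HW}
Let $G$ be a simplicial group acting on a simplicial operad $\POp$ with $\POp(0)=*$ and $\POp(1)\simeq *$. Then $\Aut^h_{\Op}(\POp\rtimes G)$ is equivalent to the automorphism space $\Aut^h_{\Pair}((G,\POp))$ of the pair, and there is a fiber sequence
\begin{equation}\label{equ:fib}
\Aut^h_{G\Op}(\POp)\to\Aut^h_{\Op}(\POp\rtimes G)\to\Aut^h_{\Mon}(G).
\end{equation}
\end{thm}

Horel and Willwacher evaluate this sequence for $\flD_2$ and its completions. In higher dimensions we obtain the following.

\begin{thm}\label{thm:framed}
Let $n\geq3$ and $0\leq s\leq n$. There are equivalences of monoids
\begin{align*}
\Aut^h_{\Op}(\hD_n\rtimes R_s)&\simeq W_s\times\Aut^h_{\Op}(\hD_{n-s}),\\
\Aut^h_{\Op}(\hD_n\rtimes W_n)&\simeq W_n,\\
\Aut^h_{\Op}(\hD_3\rtimes\widehat{\O(3)})&\simeq\widehat{\O(3)}.
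\end{align*}
\end{thm}

For $s=n-2$ the first line shows that the Grothendieck--Teichm\"uller symmetries of $\hD_2$ reappear, faithfully, in every dimension. Each further reflection destroys them. This has the following consequence for the full rotation groups.

\begin{thm}\label{thm:rot}
\begin{enumerate}
\item For $n\geq3$, every homotopy automorphism of $\hD_n\rtimes\widehat{\O(n)}$ induces on $\hD_n$ either the identity or a reflection, up to homotopy.
\item For $n\geq4$, the image of $\pi_0\Aut^h_{\Op}(\widehat{\flD}_n)\to\pi_0\Aut^h_{\Mon}(\widehat{\SO(n)})$ consists exactly of the conjugations by elements of $\O(n)$.
\end{enumerate}
\end{thm}

The target of the map in (2) contains an unstable Adams operation $\psi^q$ for each $q\in\Z_2^\times$. For $n=2$ all of these extend to the operad, by surjectivity of the cyclotomic character. For $n\geq4$ only $\psi^{\pm1}$ do. Thus the Galois symmetry of $\flD_2$, which persists for the unframed operads $\hD_n$ \cite{BH}, has no analog for $\flD_n$.

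\begin{cor}\label{cor:alg}
For $n\geq4$ the operad $\flD_n$ is not weakly equivalent to the complex points of an operad in smooth varieties over a number field.
\end{cor}

The proof of Theorem \ref{thm:main} has two steps. The configurations that are symmetric under a reflection, up to relabeling, form copies of the spaces of Voronov's Swiss-cheese operad \cite{Vo}. Lannes' theory finds these spaces inside any cohomology disks operad; this use of homotopy fixed points goes back to the uniqueness theorem of Dwyer, Miller and Wilkerson \cite{DMW}. A final object argument then rebuilds the direction normal to the mirror. It is modeled on Lurie's proof of the Deligne conjecture \cite[\S5.3.1]{HA}, see also \cite{Th}.

The method is specific to the prime $2$. We also do not determine the whole automorphism space for $G=\SO(n)$, $n\geq 3$, or for $G=\O(n)$, $n\geq4$; see Section \ref{sec:remark}.

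\section{Completions, fixed points and algebra objects}

\subsection{Operads and their completions}
We work in $\infty$-categories, so all mapping spaces, limits and fixed points are derived. A map of $2$-profinite spaces is an equivalence if and only if it is an isomorphism on continuous mod $2$ cohomology, and this cohomology satisfies the K\"unneth formula \cite{Mo}, \cite[\S3]{DAG}. Completion preserves cohomology and has a right adjoint $|-|$. In particular it preserves finite products of spaces with finite-dimensional cohomology.

As in \cite{Ho}, a $2$-profinite operad is a product-preserving functor from the algebraic theory of operads to $2$-profinite spaces. If $\POp$ has finite-dimensional cohomology in each arity, then $\widehat\POp$ is such an operad, and
\[
\Map(\widehat\POp,\QOp)\simeq\Map(\POp,|\QOp|).
\]
The definition of a cohomology $n$-disks operad applies verbatim to $2$-profinite operads.

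For $n\geq3$ the components of the spaces $\lD_n(r)\times G^r$ are nilpotent of finite type. For such spaces $|\widehat X|$ is the usual $2$-completion and $X\to|\widehat X|$ is a mod $2$ equivalence. We may therefore regard the operads in Theorems \ref{thm:framed} and \ref{thm:rot} as simplicial operads without changing their automorphism spaces, and Theorem \ref{thm:HW} applies to them.

\subsection{Homotopy fixed points}
Let $C=\{1,\tau\}$ be the group of order two, with $H^*(BC)=\F_2[t]$. For a finite-dimensional $\F_2[C]$-module $M$ put $\Ta(M)=\ker(1+\tau)/\mathrm{im}(1+\tau)$. This functor preserves tensor products and turns short exact sequences into exact triangles. For a permutation module it has the fixed basis elements as a basis.

\begin{thm}[Lannes \cite{La}, Morel \cite{Mo}, Dwyer--Wilkerson \cite{DW1}]\label{thm:smith}
Let $X$ be a $2$-profinite space with a $C$-action and with $H^*(X)$ finite-dimensional. Then restriction is an isomorphism
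\[
H^*_C(X)[t^{-1}]\cong H^*(X^{hC})\otimes\F_2[t^{\pm1}].
\]
If $X$ is the completion of a finite $C$-CW complex $K$, then $\widehat{K^C}\to X^{hC}$ is an equivalence.
\end{thm}

The last assertion is the generalized Sullivan conjecture. It applies to configuration spaces, which are equivariantly homotopy finite. Hence $\hD_{V}^{\,hC}\simeq\hD_{V^C}$ for any orthogonal representation $V$ of $C$. Inverting $t$ in the Serre spectral sequence gives two further consequences.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} We have $\dim H^*(X^{hC})\leq\dim\Ta(H^*X)$.
\item\label{S2} An equivariant map that is an isomorphism on $\Ta(H^*(-))$ is an equivalence on homotopy fixed points.
\end{enumerate}

In Section \ref{sec:appl} we also need the following facts on classifying spaces.

\begin{thm}[\cite{La,DW2,JMO1,JMO2}]\label{thm:BG}
Let $K$ be a compact Lie group with maximal torus $T$, such that $\pi_0K$ is a $2$-group.
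\begin{enumerate}
\item For an elementary abelian $2$-group $E$, every map $BE\to B\widehat K$ is homotopic to one induced by a homomorphism $j:E\to K$. Its component in $\Map(BE,B\widehat K)$ is the $2$-completed classifying space of the centralizer of $j$.
\item Every self-equivalence of $B\widehat K$ lifts, up to homotopy, to a self-map of $B\widehat T$.
\item If $K$ is connected, then two self-equivalences of $B\widehat K$ that are homotopic on $BT$ are homotopic. The component of the identity in $\Map(B\widehat K,B\widehat K)$ is the $2$-completed classifying space of the center of $K$.
\end{enumerate}
\end{thm}

\subsection{Algebra objects}
We write $\Alg$ for associative algebras and $\Alg_m$ for $\lD_m$-algebras. We use four results from \cite{HA}.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} \cite[\S3.2.2] If a $\lD_m$-monoidal $\infty$-category $\cE$ has a final object, then so does $\Alg_m(\cE)$, and an algebra is final if and only if its underlying object is. In particular such algebras form a contractible space.
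\item\label{A2} \cite[\S4.7.1] Let $M$ be an object of an $\infty$-category that is left-tensored over a monoidal $\infty$-category $\cD$. The pairs $(Y,\,Y\otimes M\to M)$ with $Y\in\cD$ form a monoidal $\infty$-category $\cD[M]$ under composition, right fibered over $\cD$. An algebra in $\cD[M]$ is the same as an algebra in $\cD$ together with an action on $M$.
\item\label{A3} \cite[\S2.2.2] Let $F:\cB\to\cB'$ be symmetric monoidal and $A\in\Alg_m(\cB')$. The pairs $(X,FX\to A)$ form a $\lD_m$-monoidal $\infty$-category $\cB_{/A}$. Its $\lD_m$-algebras are the $X\in\Alg_m(\cB)$ with an algebra map $FX\to A$. Also, if $\cE$ is monoidal with unit $\one$, then $\cE_{\one/}$ is monoidal and has the same algebras as $\cE$.
\item\label{A4} \cite[Theorem 5.1.2.2] For $\cC$ symmetric monoidal we have $\Alg_{m+1}(\cC)\simeq\Alg(\Alg_m(\cC))$.
\end{enumerate}
The equivalence \ref{A4} is Dunn's additivity theorem, and it is induced by the product of little cubes. It is therefore $C$-equivariant, with $C$ acting on $\lD_{m+1}$ by reflecting the last coordinate and on $\Ass$ by reversing the order. Under it, restriction to $\lD_m$ becomes the forgetful functor.

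\section{Proof of Theorem \ref{thm:main}}

\subsection{Extending a morphism across a mirror}
Let $\QOp$ be a reduced operad with a $C$-action. Label the inputs of $\QOp(2l+k)$ by $y_1,\dots,y_l,\bar y_1,\dots,\bar y_l,x_1,\dots,x_k$. Let $C$ act on this space by the given action, composed with the permutation that exchanges each $y_i$ with $\bar y_i$. We set
\[
\QOp\langle l,k\rangle=\QOp(2l+k)^{hC},\qquad \Omega=\pi_0\QOp\langle1,0\rangle .
\]
The spaces $\QOp\langle0,k\rangle$ form the reduced operad $\QOp^{hC}$. For $\mu\in\Omega$, a point of $\QOp\langle l,0\rangle$ has \emph{type $\mu$} if its restriction to each pair $(y_i,\bar y_i)$ lies in $\mu$. These points form a union of components $\QOp\langle l,0\rangle_\mu$. We consider two conditions, both about maps that forget inputs.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} For all $l$ and $\mu$, the map $\QOp\langle l,0\rangle_\mu\to\QOp(l)$ that keeps $y_1,\dots,y_l$ is an equivalence.
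\item\label{M2} For all $l$ and $k$, the map $\QOp\langle l,k\rangle\to\QOp\langle l,0\rangle\times\QOp\langle0,k\rangle$ is an equivalence.
\end{enumerate}
For $l=1$ the first condition says that $\QOp\langle1,0\rangle\simeq\Omega$. The model to keep in mind is the strict fixed point set in a configuration space. There the $x_j$ lie on the mirror, $\bar y_i$ is the mirror image of $y_i$, and $\Omega$ is the set of the two sides.

\begin{prop}\label{prop:mirror}
Let $\QOp$ be a reduced operad in spaces with a $C$-action satisfying \ref{M1} and \ref{M2}. Then for every $m\geq1$ the map
\[
\Map_{C\Op}(\lD_{m+1},\QOp)\to\Omega\times\Map_{\Op}(\lD_m,\QOp^{hC})
\]
is an equivalence. Here the first component evaluates on two disks placed symmetrically on the last axis, and the second restricts to $\lD_m$.
\end{prop}

We first describe algebras with an anti-involution. Let $\cD$ be a symmetric monoidal $\infty$-category with a $C$-action, and suppose that its unit $\one$ is initial. The functor $\otimes:\cD\times\cD\to\cD$ is equivariant for the action $(X,Y)\mapsto(\tau Y,\tau X)$ on the source. On homotopy fixed points it gives a symmetric monoidal functor
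\[
N:\cD\to\cD^{hC},\qquad NY=Y\otimes\tau Y.
\]
Since $\one$ is initial, every module $M$ over an algebra $B$ receives a canonical map $B=B\otimes\one\to B\otimes M\to M$. We let $C$ act on $\Alg(\cD)$ by $B\mapsto\tau B^{op}$.

\begin{lemma}\label{lem:inv}
The space of objects of $\Alg(\cD)^{hC}$ is equivalent to the space of pairs $(B,M)$, where $B\in\Alg(\cD)$ and $M$ is a left $NB$-module in $\cD^{hC}$, such that the canonical map $B\to M$ is an equivalence in $\cD$. The underlying object in $\cD^{hC}$ corresponds to $M$.
\end{lemma}

\begin{proof}
Let $\BMod(\cD)$ be the $\infty$-category of triples $(B_1,M,B_2)$ of two algebras and a bimodule. Reversal of the order acts on the colored operad governing such triples, and the functor $\delta:B\mapsto(B,B,B)$ is equivariant for reversal.

We claim that $\delta$ identifies the space of algebras with the space of triples for which both maps $B_i\to M$ are equivalences. As $\delta$ is a section of the projection to $B_2$, it suffices to show that this projection has contractible fibers. Fix $B_2=B$. The condition on $B\to M$ says that $M$ is initial in $\RMod_B(\cD)$, which is a contractible choice. A bimodule structure on $M$ is an action of $B_1$ on $M\in\RMod_B(\cD)$, by \cite[Theorem 4.3.2.7]{HA}. The right module $Y\otimes M$ is free on $Y$, so that $\cD[M]\simeq\cD_{/M}$. The condition on $B_1\to M$ says that the underlying object of $\cD[M]$ is final. By \ref{A1} and \ref{A2} this is again a contractible choice, and the claim follows.

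Next, a $(B_1,B_2)$-bimodule is a left $B_1\otimes B_2^{op}$-module. This defines a functor
\begin{equation}\label{equ:bmod}
\BMod(\cD)\to\bigl(\Alg(\cD)\times\Alg(\cD)\bigr)\times_{\Alg(\cD)}\LMod(\cD),\qquad (B_1,M,B_2)\mapsto(B_1,B_2^{op},M).
\end{equation}
It is an equivalence. Indeed, after embedding $\cD$ in its presheaves with the Day convolution, the two fibers over $(B_1,B_2)$ are monadic, and both have the free objects $B_1\otimes X\otimes B_2$.

The functor \eqref{equ:bmod} is defined by symmetric monoidal functors between the envelopes of discrete operads, which are ordinary categories. There, reversal changes the product of the two algebras only by the symmetry isomorphism, whose square is the identity. So \eqref{equ:bmod} takes reversal to the action that exchanges the two copies of $\Alg(\cD)$ and is trivial on $\LMod(\cD)$. Everything is natural in $\cD$, hence also equivariant for the combined action with $\tau$. The homotopy fixed points of the target are $\Alg(\cD)\times_{\Alg(\cD^{hC})}\LMod(\cD^{hC})$, with the pullback taken along $N$. Together with the claim this proves the lemma.
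\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mirror}]
Let $\cC$ be the symmetric monoidal envelope of $\QOp$. Its objects are the powers $a^{\otimes r}$ of one object $a$, and
\[
\Map_\cC(a^{\otimes r},a^{\otimes s})=\coprod_{f:\{1,\dots,r\}\to\{1,\dots,s\}}\ \prod_{j=1}^s\QOp(f^{-1}(j)).
\]
Since $\QOp$ is reduced, the unit is initial and $\Map_\cC(a,a)\simeq*$. Hence $a$ lifts uniquely to $\cC^{hC}$, and a map $\lD_m\to\QOp$ is the same as a $\lD_m$-algebra in $\cC$ whose underlying object is equivalent to $a$. Moreover
\begin{equation}\label{equ:Qlk}
\Map_{\cC^{hC}}\bigl(N(a^{\otimes l})\otimes a^{\otimes k},a\bigr)\simeq\QOp\langle l,k\rangle .
\end{equation}

Put $\cD=\Alg_m(\cC)$. Its unit is initial and $\cD^{hC}=\Alg_m(\cC^{hC})$. Fix $\mu\in\Omega$ and a map $\lD_m\to\QOp^{hC}$, that is, an algebra $A\in\cD^{hC}$ with underlying object $a$. By \ref{A4} and Lemma \ref{lem:inv}, the fiber over $(\mu,A)$ is the space of algebras $B\in\Alg(\cD)$ with an action of $NB$ on $A$ such that
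\begin{itemize}
\item the underlying object of $B$ is $a$, and
\item the map $Na\to a$ underlying $NB\to A$ is $\mu$.
\end{itemize}
We have to show that this space is contractible.

We regard $\cD^{hC}$ as left-tensored over $\cD$ through $N$, and put $\cE=\cD[A]_{\one/}$. An object of $\cE$ consists of $Y\in\cD$, a map $u:NY\otimes A\to A$, and a homotopy $u|_A\simeq\id$. By \ref{A2} and \ref{A3}, an algebra in $\cE$ is an algebra $B$ with an action of $NB$ on $A$. Let $\cE^\mu\subset\cE$ be the full subcategory on which the map underlying $u|_{NY}$ has type $\mu$. The tensor product of $(Y,u)$ and $(Y',u')$ restricts to $u$ on $NY$ and to $u'$ on $NY'$, so $\cE^\mu$ is a monoidal subcategory. By \ref{A1} it remains to prove:

\smallskip
\emph{The $\infty$-category $\cE^\mu$ has a final object, and $(Y,u)$ is final if and only if $Y$ has underlying object $a$.}
\smallskip

Let $\cF\subset\cC^{hC}$ be the full subcategory on the powers of $a$. We apply \ref{A3} to the functor $N$ on $\cC$, to the inclusion of $\cF$, and to the functor $(Y,X)\mapsto NY\otimes X$ on $\cC\times\cF$. As the unit is initial, there are monoidal transformations $NY\to NY\otimes X\leftarrow X$. They induce a $\lD_m$-monoidal functor
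\[
(\cC\times\cF)_{/A}\to\cC_{/A}\times\cF_{/A}.
\]
This is a map of right fibrations over $\cC\times\cF$. By \eqref{equ:Qlk} and \ref{M2} it is an equivalence on fibers, hence an equivalence. Passing to $\lD_m$-algebras, we find for all $Y\in\cD$ that
\[
\Map_{\cD^{hC}}(NY\otimes A,A)\simeq\Map_{\cD^{hC}}(NY,A)\times\Map_{\cD^{hC}}(A,A).
\]
Therefore $u\mapsto u|_{NY}$ is an equivalence $\cE\simeq\Alg_m(\cC_{/A})$.

Let $\cC^\mu_{/A}\subset\cC_{/A}$ be the full subcategory of maps of type $\mu$. The restriction of a product $NY\otimes NY'\to a\otimes a\to a$ to either factor is the original map, so this is a $\lD_m$-monoidal subcategory, and $\cE^\mu\simeq\Alg_m(\cC^\mu_{/A})$. The map $h\mapsto\mu\circ Nh$ from $\QOp(l)$ to $\QOp\langle l,0\rangle_\mu$ is a section of the map in \ref{M1}, hence an equivalence. This says that $(a,\mu)$ is final in $\cC^\mu_{/A}$. The assertion now follows from \ref{A1}.
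\end{proof}

\subsection{Smith theory for cohomology disks operads}
For a finite set $S$ let $\cA(S)$ be the Arnold algebra. This is the commutative $\F_2$-algebra with generators $\omega_{ij}=\omega_{ji}$, for $i\neq j$ in $S$, and relations
\[
\omega_{ij}^2=0,\qquad \omega_{ij}\omega_{ik}+\omega_{ij}\omega_{jk}+\omega_{ik}\omega_{jk}=0 .
\]
Recall from \cite{Co} that $\cA(S\sqcup\{y\})$ is a free $\cA(S)$-module on $1$ and the $\omega_{yi}$. In particular $\dim\cA(S)=|S|!$.

\begin{lemma}\label{lem:arnold}
Let $\QOp$ be a cohomology $n$-disks operad with $n\geq2$. Then $H^*(\QOp(S))\cong\cA(S)$, with $\omega_{ij}$ the pullback of the generator of $H^{n-1}(\QOp(2))$.
\end{lemma}

\begin{proof}
The first relation is clear. Consider the three composition maps $\QOp(2)\times\QOp(2)\to\QOp(3)$, in which the inner operation has inputs $\{1,2\}$, $\{1,3\}$ or $\{2,3\}$. The class $\omega_{ij}$ pulls back to the generator of the inner factor if $\{i,j\}$ is the inner pair, and to that of the outer factor otherwise. So the three classes $\omega_{ij}$ have linearly independent images. The three products $\omega_{ij}\omega_{ik}$ have the images $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$.

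The image of $H^*(\QOp(3))$ thus has dimension at least $1+3+2=3!$, and the three maps are jointly injective on cohomology. The second relation follows. Now $\cA(S)\to H^*(\QOp(S))$ is a surjection between spaces of the same dimension.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $S=S'\sqcup S''$ be a $C$-set, where $S'$ consists of $l$ free orbits and $S''$ of fixed points. Then $\cA(S')\otimes\cA(S'')\to\cA(S)$ is an isomorphism on $\Ta$, and $\dim\Ta(\cA(S'))\leq2^l\,l!$.
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. Add a free orbit $\{y,\bar y\}$ to $S$, and consider the $C$-module
\[
\Phi_S=\F_2\otimes_{\cA(S)}\cA(S\sqcup\{y,\bar y\}).
\]
Put $u_i=\omega_{yi}$, $v_i=\omega_{\bar yi}$ and $w=\omega_{y\bar y}$. A basis of $\Phi_S$ is given by $1$, $w$, $u_i$, $v_i$, $u_iv_j$ and $u_iw$, for $i,j\in S$. Writing $\bar\imath=\tau i$, we have
\[
\tau w=w,\qquad\tau u_i=v_{\bar\imath},\qquad\tau(u_iv_j)=u_{\bar\jmath}v_{\bar\imath},\qquad\tau(u_iw)=u_{\bar\imath}w+u_{\bar\imath}v_{\bar\imath},
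\]
the last equation by the Arnold relation.

The basis elements other than the $u_iw$ span a permutation submodule, whose fixed basis elements are $1$, $w$ and the $u_iv_{\bar\imath}$. The quotient is the permutation module on $S$. The connecting map in $\Ta$ sends the class of $u_iw$, for $i\in S''$, to $u_iv_i$, and is thus injective. Hence $\Ta(\Phi_S)$ has the basis
\[
1,\quad w,\quad u_iv_{\bar\imath}\quad(i\in S').
\]
So it has dimension $2(l+1)$, and $\Phi_{S'}\to\Phi_S$ is an isomorphism on $\Ta$.

Now consider the map $\cA(S'\sqcup\{y,\bar y\})\otimes\cA(S'')\to\cA(S\sqcup\{y,\bar y\})$. Filter its source and target by the powers of the augmentation ideals of $\cA(S')\otimes\cA(S'')$ and $\cA(S)$, respectively. By freeness, the associated graded map is
\[
\cA(S')\otimes\cA(S'')\otimes\Phi_{S'}\to\cA(S)\otimes\Phi_S .
\]
It is an isomorphism on $\Ta$ by induction, which proves the first claim. The same filtration gives $\dim\Ta(\cA(S'\sqcup\{y,\bar y\}))\leq2(l+1)\dim\Ta(\cA(S'))$, which proves the second.
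\end{proof}

\begin{prop}\label{prop:smith}
Let $n\geq1$, let $\QOp$ be a $2$-profinite cohomology $(n+1)$-disks operad, and let $C\subset R_{n+1}$ be the last factor. Then $\QOp^{hC}$ is a cohomology $n$-disks operad. Moreover $|\QOp|$ satisfies \ref{M1} and \ref{M2}, with $\Omega=\{\pm e_{n+1}\}$.
\end{prop}

\begin{proof}
By condition (a) and Theorem \ref{thm:smith} we have $\QOp\langle0,2\rangle\simeq\widehat S^{n-1}$, equivariantly for $R_n\times\Sigma_2$. Likewise $\QOp\langle1,0\rangle$ is the fixed point set $\{\pm e_{n+1}\}$ of $-\tau$ on $S^n$.

Since $\QOp(2)$ has a homotopy fixed point, the generator of $H^n(\QOp(2))$ lifts to equivariant cohomology. By (b) and the Leray--Hirsch theorem, $H^*_C(\QOp(r))$ is a free $\F_2[t]$-module of rank $r!$ and a quotient of $H^*_C(\QOp(2)^{\binom r2})$. After inverting $t$, Theorem \ref{thm:smith} gives condition (b) for $\QOp^{hC}$.

The functor $|-|$ preserves limits, so we may check \ref{M1} and \ref{M2} in $2$-profinite spaces. Condition \ref{M2} follows from Lemmas \ref{lem:arnold} and \ref{lem:tate} and from \ref{S2}.

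By the same lemmas and \ref{S1}, we have $\dim H^*(\QOp\langle l,0\rangle)\leq2^l\,l!$. The transpositions $(y_i\,\bar y_i)$ permute the $2^l$ fibers of $\QOp\langle l,0\rangle\to\Omega^l$ transitively. Hence
\[
\dim H^*(\QOp\langle l,0\rangle_\mu)\leq l!=\dim H^*(\QOp(l)).
\]
The map in \ref{M1} has the section $h\mapsto\mu(h,\tau h)$, so it is injective on cohomology. By the inequality it is bijective on cohomology, and hence an equivalence.
\end{proof}

In the situation of Proposition \ref{prop:smith}, let $K\subset R_n$ be any subgroup. The map of Proposition \ref{prop:mirror} is $K$-equivariant by naturality, and $K$ acts trivially on $\Omega$. Taking homotopy fixed points for $K$ we obtain an equivalence
\begin{equation}\label{equ:step}
\Map_{(K\times C)\Op}(\hD_{n+1},\QOp)\simeq\{\pm e_{n+1}\}\times\Map_{K\Op}(\hD_n,\QOp^{hC}).
\end{equation}

\subsection{Proof of the first part of Theorem \ref{thm:main}}
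We may assume that $\QOp$ is $2$-profinite. Let $n=1$. Then $\QOp(2)$ is a free $\Sigma_2$-orbit, and by (b) the space $\QOp(r)$ is a subset of $\QOp(2)^{\binom r2}$ with $r!$ elements. The iterated composites of a binary operation already give $r!$ distinct elements, one for each linear order. So $\QOp\cong\Ass$. The action is determined by its effect in arity $2$, so it is the reversal. There are exactly two maps $\Ass\to\Ass$, and both are equivariant.

By \eqref{equ:step} with $K=R_n$, and induction, the mapping space is a set with $2^n$ elements for all $n$. Let $f:\hD_n\to\QOp$ be any operad map. In arity $2$ it is a $\Sigma_2$-equivariant self-map of $\widehat S^{n-1}$. It has odd degree, because the antipodal action has Euler class $t^n\neq0$. By (b) for $\lD_n$, the map $f$ is surjective on cohomology in each arity. Both sides have dimension $r!$, so $f$ is an equivalence. \hfill\qed

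\subsection{Proof of the second part of Theorem \ref{thm:main}}\label{sec:part2}
Let $\tau_i$ be the $i$-th coordinate reflection, and put
\begin{equation}\label{equ:Omega}
\Omega_i=\hD_n(2)^{h\langle\tau_i\cdot(12)\rangle}\simeq\{\pm e_i\}.
\end{equation}
An $R_s$-equivariant endomorphism of $\hD_n$ acts on $\Omega_i$ for each $\tau_i\in R_s$. It commutes with $\Sigma_2$, so it acts by a sign. These signs and the homotopy fixed points define a map of monoids
\[
\Map_{R_s\Op}(\hD_n,\hD_n)\to R_s\times\Map_{\Op}(\hD_{n-s},\hD_{n-s}).
\]
It is the composite of $s$ instances of \eqref{equ:step}, hence an equivalence. If $s=n$, the last step is instead the case $n=1$ treated above. Passing to invertible components finishes the proof. \hfill\qed

Note that $g\in R_s$, viewed as an equivariant automorphism, is sent to $(g,\id)$. In particular every $R_n$-equivariant endomorphism of $\hD_n$ is homotopic to a unique sign change.

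\section{Application to the framed little disks operads}\label{sec:appl}

Throughout this section $n\geq3$. Using Theorem \ref{thm:HW}, we write an automorphism of a framed operad as a pair $(\phi,\alpha)$. Here $\phi$ is an automorphism of the group, and $\alpha$ is a $\phi$-equivariant automorphism of $\hD_n$.

\subsection{Equivariant automorphisms}
We begin with the fiber of \eqref{equ:fib}. Let $Y=\Map_{\Op}(\hD_n,\hD_n)$, with $\O(n)$ acting by conjugation. For a closed subgroup $G\subset\O(n)$ let $Z(G)$ be its centralizer in $\O(n)$. We call $G$ \emph{rigid} if $Z(G)$ is finite and the natural map $Z(G)\to Y^{hG}$ is an equivalence. In that case $\Aut^h_{G\Op}(\hD_n)\simeq Z(G)$.

\begin{prop}\label{prop:rigid}
The groups $R_n$, $W_n$ and $\O(2)^m\times R_{n-2m}$ are rigid, as is the normalizer of a maximal torus of $\O(n)$. For $n=3$ the group $\O(3)$ is rigid.
\end{prop}

\begin{proof}
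The group $R_n$ is rigid by Section \ref{sec:part2}. If $H$ is rigid, and normal of finite index in $G$, then
\[
Y^{hG}\simeq(Y^{hH})^{h(G/H)}\simeq Z(H)^{G/H}=Z(G),
\]
so $G$ is rigid. This covers $W_n$, and it reduces the torus normalizer to the case $G=\O(2)^m\times R_{n-2m}$.

The space $Y$ is a limit of $2$-complete spaces. Hence $Y\simeq\Map(E,Y)$ for every $\F_2$-acyclic space $E$. If $E$ is a homotopy colimit of orbits $G/G_j$, it follows that $Y^{hG}\simeq\lim_jY^{hG_j}$.

For $G=\O(2)^m\times R_{n-2m}$, let $G_j$ be generated by $R_n$ and the $2^j$-torsion of $\SO(2)^m$. Then $G_1=R_n$ and $G_j$ is normal in $G_{j+1}$, so all $G_j$ are rigid. The maps $G/G_j\to G/G_{j+1}$ are the squaring maps of a torus, and their telescope is $\F_2$-acyclic. Hence $Y^{hG}\simeq\bigcap_jZ(G_j)=Z(G)$.

For $G=\O(3)$ we use the homotopy pushout $E$ of
\[
G/W_3\leftarrow G/(W_2\times\O(1))\to G/(\O(2)\times\O(1)).
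\]
It is the homotopy fiber of the map $B\Sigma_4\cup_{BD_8}B\O(2)\to B\SO(3)$, with $D_8$ the dihedral group of order $8$. This map is a mod $2$ equivalence \cite{DMW,JMO1}, so $E$ is $\F_2$-acyclic. The three isotropy groups are rigid, and the pullback of their centralizers is $\{\pm1\}=Z(G)$.
\end{proof}

\subsection{Two lemmas on families}
We next study the image of the second map in \eqref{equ:fib}. Let $K$ be a compact Lie group such that $\pi_0K$ is a $2$-group, and let $\rho:K\to\O(d)$ be a representation, $d\geq2$. Suppose we are given a family of $2$-profinite operads over $B\widehat K$ whose pullback to $BK$ is $\hD_d$ with the action through $\rho$. Let $\phi$ be a self-equivalence of $B\widehat K$, and let $\alpha$ be a self-equivalence of the family covering $\phi$.

On fibers, $\alpha$ gives a class in $\pi_0\Aut^h_{\Op}(\hD_d)$, well defined up to composition with a reflection. We denote its degree on $\hD_d(2)\simeq\widehat S^{d-1}$ by $\deg\alpha\in\Z_2^\times$.

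\begin{lemma}\label{lem:lin}
Suppose there is a homomorphism $i:R_d\to K$ such that $\rho i$ is the standard inclusion. Then on fibers $\alpha$ is homotopic to an element of $\O(d)$. In particular $\deg\alpha=\pm1$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:BG}(1) we have $\phi\circ Bi\simeq Bj$ for some homomorphism $j:R_d\to K$. So $\alpha$ is an $R_d$-equivariant equivalence from $\hD_d$ with the action $\rho i$ to $\hD_d$ with the action $\rho j$. Apply Theorem \ref{thm:smith} in arity $2$. It shows that each element of $R_d$ has fixed subspaces of the same dimension in the two representations. They thus have the same character, and are conjugate by some $u\in\O(d)$. Now $u^{-1}\alpha$ is an $R_d$-equivariant automorphism of $\hD_d$. By Theorem \ref{thm:main} it is homotopic to a sign change.
\end{proof}

Let $T\subset K$ be a maximal torus, and let $g$ be a self-map of $B\widehat T$ lifting $\phi$. Put $e=\lfloor d/2\rfloor$, and let $x_1,\dots,x_e\in H^2(BT;\Z_2)$ be the Euler classes of the $e$ planes in a decomposition of $\rho|_T$.

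\begin{lemma}\label{lem:euler}
We have $g^*(x_1\cdots x_e)=\pm\deg(\alpha)\,x_1\cdots x_e$.
\end{lemma}

\begin{proof}
In arity $2$, the map $\alpha$ gives a self-map of the completed sphere bundle of $\rho|_T$ that covers $g$. If $d$ is even, the claim is the naturality of the Euler class.

If $d$ is odd, we use $2$-adic cohomology with $2$ inverted. The cohomology of the total space is then free over that of the base on $1$ and $y$, where $y$ is the Euler class of the vertical tangent bundle, and $y^2=(x_1\cdots x_e)^2$. Among the classes of its degree with the same restriction to the fiber, $y$ is the only one whose square comes from the base. Hence $\alpha^*y=\pm\deg(\alpha)\,y$, and the claim follows by squaring.
\end{proof}

\subsection{Proof of Theorem \ref{thm:framed}}
Let $G=R_s$ or $W_n$, and let $(\phi,\alpha)$ be an automorphism of $(G,\hD_n)$. The reflections in $G$ are the involutions whose homotopy fixed points in $\hD_n(2)$ form an $(n-2)$-sphere. So $\phi$ permutes the reflections. It also permutes the coordinate reflections: for $G=W_n$ with $n\geq3$, they form the only conjugacy class of reflections whose members commute pairwise.

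Therefore $(\phi,\alpha)$ acts by a signed permutation $u$ on the union of the sets $\Omega_i$ of \eqref{equ:Omega}, for $\tau_i\in G$. This defines a homomorphism from $\pi_0\Aut^h_{\Pair}((G,\hD_n))$ to $W_s$, respectively $W_n$, which is split by the geometric action. Conjugation by $(\phi,\alpha)$ takes the inner automorphism given by $g\in G$ to the one given by $\phi(g)$. Hence $\phi(g)=ugu^{-1}$.

For $G=R_s$, the element $u$ and the homotopy fixed points define a map of monoids
\[
\Aut^h_{\Op}(\hD_n\rtimes R_s)\to W_s\times\Aut^h_{\Op}(\hD_{n-s}).
\]
Both sides map onto $\Sigma_s$. By \eqref{equ:fib}, the map on fibers is the equivalence of Theorem \ref{thm:main}(2). This proves the first line.

For $G=W_n$, the image of the second map in \eqref{equ:fib} is the group $W_n/\{\pm1\}$ of inner automorphisms. The fiber is $\{\pm1\}$ by Proposition \ref{prop:rigid}. So the geometric action of $W_n$ is an equivalence onto the automorphism space.

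Finally let $G=\O(3)$, so that $B\widehat G=X\times BC$ with $X=B\widehat{\SO(3)}$. For an automorphism $(\phi,\alpha)$, Lemmas \ref{lem:lin} and \ref{lem:euler} give $g^*x_1=\pm x_1$. By Theorem \ref{thm:BG}(3), the self-map of the universal cover $X$ induced by $\phi$ is homotopic to the identity.

Let $U\subset\Aut^h_{\Mon}(\widehat G)$ be the space of pointed self-equivalences of $X\times BC$ with this property. Such a map is determined by its component in $X$. So $U$ is the fiber of the evaluation map
\[
\Map\bigl(BC,\Map(X,X)_{\id}\bigr)\to X.
\]
The source is contractible by Theorem \ref{thm:BG}(3). Thus $U\simeq\widehat{\SO(3)}$, acting by conjugation.

The map $BG\to B\widehat G$ has $\F_2$-acyclic fibers, so $Y^{h\widehat G}\simeq Y^{hG}\simeq\{\pm1\}$ by Proposition \ref{prop:rigid}. Inner automorphisms map the fiber sequence $\{\pm1\}\to\widehat{\O(3)}\to\widehat{\SO(3)}$ to \eqref{equ:fib}, with the base restricted to $U$. We have shown that this is an equivalence on the fiber and on the base, which proves the third line. \hfill\qed

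\subsection{Proof of Theorem \ref{thm:rot}}
The first part is Lemma \ref{lem:lin} for $K=\O(n)$.

For the second part let $G=\SO(n)$ with $n\geq4$, and put $m=\lfloor n/2\rfloor\geq2$. Conjugations by elements of $\O(n)$ extend to $\flD_n$. Conversely, let $(\phi,\alpha)$ be an automorphism. We view it as a self-equivalence of the family of operads $\hD_n$ over $B\widehat G$.

Let $z:C\to G$ be given by $\mathrm{diag}(1,\dots,1,-1,-1)$. By Theorem \ref{thm:BG}(1), the map $\phi\circ Bz$ is induced by an involution. By Theorem \ref{thm:smith} in arity $2$, its fixed subspace has dimension $n-2$, so it is conjugate to $z$. Hence $\phi$ lifts to a self-equivalence $\phi'$ of
\[
\Map(BC,B\widehat G)_{Bz}\simeq B\widehat K,\qquad K=\mathrm{S}(\O(n-2)\times\O(2)).
\]
To a map $BC\to B\widehat G$ we assign the homotopy fixed points of the pulled back family. This defines a family of operads over $B\widehat K$, and $\alpha$ induces a self-equivalence $\alpha'$ of it that covers $\phi'$. By Theorem \ref{thm:smith}, its pullback to $BK$ is $\hD_{n-2}$, with $K$ acting through $\O(n-2)$. The projection $K\to\O(n-2)$ has the section $h\mapsto(h,\mathrm{diag}(\det h,1))$. So Lemma \ref{lem:lin} applies, and $\deg\alpha'=\pm1$.

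The groups $K$ and $G$ have a common maximal torus $T=\SO(2)^m$. We number the Euler classes $x_1,\dots,x_m$ so that $x_m$ belongs to the last two coordinates. Let $g$ be a self-map of $B\widehat T$ that lifts $\phi'$, and hence $\phi$. Lemma \ref{lem:euler}, applied to $\alpha$ and to $\alpha'$, gives
\[
g^*(x_1\cdots x_m)=\pm\deg(\alpha)\,x_1\cdots x_m,\qquad g^*(x_1\cdots x_{m-1})=\pm x_1\cdots x_{m-1}.
\]
By the first equation and unique factorization, $g^*x_i=q_ix_{\pi(i)}$ for a permutation $\pi$ and units $q_i\in\Z_2^\times$. The class $g^*(\sum x_i^2)$ comes from $B\widehat G$, so it is symmetric. Hence $q_i=\pm q$ for a single $q$. The second equation now reads $q^{m-1}=\pm1$. The only roots of unity in $\Z_2$ are $\pm1$, so $q=\pm1$.

Thus $g$ is a signed permutation, and it is induced by conjugation by an element of $\O(n)$. By Theorem \ref{thm:BG}(3), $\phi$ is homotopic to this conjugation. The homotopy can be taken pointed, since $B\widehat G$ is simply connected. \hfill\qed

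\subsection{Proof of Corollary \ref{cor:alg}}
Suppose that $\POp$ is an operad in smooth varieties over a number field $k\subset\mathbb C$, with $\POp(\mathbb C)\simeq\flD_n$. By the comparison theorem, the $2$-profinite \'etale homotopy type of $\POp_{\bar k}$ is $\widehat\flD_n$. So the Galois group of $k$ acts on this operad.

By Theorem \ref{thm:rot}, the induced action on $H^3_{\text{\'et}}(\POp(1)_{\bar k};\Q_2)\cong H^3(\SO(n);\Q_2)\neq0$ factors through $\pi_0\O(n)$. On the other hand $\POp(1)$ is smooth, so at almost all primes the Frobenius eigenvalues on this group have weight at least $3$, by \cite[3.3.5]{De}. They are therefore not roots of unity, a contradiction. \hfill\qed

\subsection{A remark about the remaining cases}\label{sec:remark}
For $n\geq4$, Proposition \ref{prop:rigid} shows that every $\O(n)$-equivariant automorphism of $\hD_n$ becomes $\pm1$ after restriction to the normalizer of a maximal torus. We do not know whether $\O(n)$ itself is rigid. The decomposition of $B\O(n)$ in \cite{JMO1} then involves subgroups that contain no reflection, such as the extraspecial group of order $32$ in $\O(4)$. Proposition \ref{prop:mirror} gives no information on their homotopy fixed points. For the same reason, Theorem \ref{thm:rot} determines the image of the second map in \eqref{equ:fib} for $\widehat{\flD}_n$, but not its fiber.

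\end{document}
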